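\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Gauge theory, taming forms and connections of large charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper the infimum of the Yang--Mills energy is determined to leading order for bundles with large second Chern class over an arbitrary closed oriented manifold, provided the rank exceeds an explicit bound. The same is done for the error in the higher dimensional anti-self-duality equations. In particular, the $Spin(7)$- and $G_2$-instanton equations are asymptotically solvable exactly when the limiting Chern class is nonnegative on all taming forms, and the basic energy estimate holds exactly when a taming form exists. On every closed manifold with holonomy $Spin(7)$ or $G_2$ asymptotic solutions with structure group $SU(2)$ are constructed for an open cone of classes. The energy estimate is shown to fail on the spinor bundle of every four-manifold that is not locally hyperK\"ahler. Exact instantons are not constructed.
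\end{abstract}

\section{Introduction}

Donaldson and Thomas~\cite{DT} proposed to obtain invariants of manifolds with special holonomy from anti-self-duality equations. If $W$ is a closed eight-manifold with holonomy $Spin(7)$ and Cayley form $\Om$, a connection $A$ on an $SU(r)$-bundle $P$ satisfies
\begin{equation}\label{Eq_Energy}
 \|F_A\|^2=8\pi^2\,c_2(P)\cdot[\Om]+4\|F_A^+\|^2 .
\end{equation}
Instantons are the connections with $F_A^+=0$, i.e. those attaining the topological lower bound. We are concerned with two basic questions about this bound.

The first is for which bundles the bound is sharp. In dimension four Taubes~\cite{Taubes} proved that instantons exist whenever the charge is large. On K\"ahler manifolds the answer is given by stability~\cite{Donaldson,UY}. For exceptional holonomy I know of no criterion. The known gluing constructions require a nearly degenerate metric~\cite{Lewis,Tanaka} or a suitable calibrated submanifold~\cite{Walpuski}. Haydys~\cite{Haydys} relates instantons to harmonic spinors by means of a Cayley fibration without singular fibres, but closed manifolds with full holonomy admit no such fibration~\cite{LMR}.

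The second question is how far the condition $d\Om=0$ can be weakened. It arises in~\cite{Haydys}, where it is proposed to study a four-manifold through instantons on the total space of its spinor bundle, whose Cayley form is usually not closed. Tian~\cite[Thm.\,6.1.3]{Tian} and Donaldson and Segal~\cite[Sect.\,3]{DS} give sufficient conditions for an energy estimate. They amount to the existence of a closed form $\Theta$ which \emph{tames} $\Om$, in the sense that $-\alpha\wedge\alpha\wedge\Theta>0$ for all nonzero anti-self-dual $\alpha$.

We answer the first question to leading order in $c_2(P)$ and the second one completely for large rank. Let $W$ be any closed oriented Riemannian manifold of dimension $n\ge5$ and let $r>n(n-1)/2$. We show in Corollary~\ref{Cor_YM} that, uniformly in $P$,
\[
 \frac1{8\pi^2}\inf_A\|F_A\|^2=\sup_\Theta\ c_2(P)\cdot[\Theta]+o(|c_2(P)|).
\]
Here $\Theta$ runs over the closed $(n-4)$-forms with $-\alpha\wedge\alpha\wedge\Theta\le|\alpha|^2\vol$ for all 2-forms $\alpha$. Thus identities like~\eqref{Eq_Energy} account for all lower bounds on the energy, to leading order. If $c_2(P_j)/m_j\to c$ with $m_j\to\infty$, and a taming form exists, then there are connections with $\|F_{A_j}^+\|^2=o(m_j)$ iff $c$ is nonnegative on all taming forms. If no taming form exists, the energy estimate fails already on the trivial bundle (Theorem~\ref{Thm_Taming}). For holonomy $Spin(7)$ or $G_2$ an open cone of classes $c$ is attained with structure group $SU(2)$ (Theorem~\ref{Thm_Holonomy}). On the spinor bundles of~\cite{Haydys} the energy estimate holds only in the locally hyperK\"ahler case (Theorem~\ref{Thm_Spinor}).

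All this follows from Theorem~\ref{Thm_Main}, the main result of the paper. It describes all weak limits of the normalized tensors $\sum_aF^a\otimes F^a$, where $F^a$ are the components of the curvature. Apart from positivity, the only constraint is the one given by Chern--Weil theory.

The results are asymptotic, and the existence problem for exact instantons remains open. Section~\ref{Sect_Concl} explains why an exact statement needs further hypotheses.

Several ideas come from other settings. The formula above is an analogue of Federer's description of the stable norm~\cite{Federer}. Theorem~\ref{Thm_Main} is modelled on the construction of surfaces with prescribed distribution of tangent planes by Burago and Ivanov~\cite{BI} and De Rosa, Lei and Young~\cite{DLY}. Lemma~\ref{Lem_Removal} adapts an argument of White~\cite{White} for maps, and Lemma~\ref{Lem_Graft} is a form of Taubes' grafting. The Hahn--Banach arguments follow Sullivan~\cite{Sullivan} and Harvey and Lawson~\cite{HL}.

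\medskip

Section~\ref{Sect_Toy} treats flat tori, and Section~\ref{Sect_Prelim} fixes notation. The main theorem is proved in Section~\ref{Sect_Main} and applied in Section~\ref{Sect_Appl}.

\section{A toy model}\label{Sect_Toy}

Let $T$ be a flat torus and let $\alpha_1,\dots,\alpha_{r-1}$ be constant 2-forms. Pick an orthonormal basis $(e_a)$ of the diagonal subalgebra $\mathfrak t\subset\mathfrak{su}(r)$, with respect to $-\tr(XY)$. The curvatures of diagonal connections of constant curvature form a lattice in $\Lambda^2\otimes\mathfrak t$. Hence for each $m\ge1$ there is such a connection with
\begin{equation}\label{Eq_Abelian}
 F=\sqrt{8\pi^2m}\ \sum_a\alpha_a\,e_a+O(1).
\end{equation}
Its second Chern class is $-m\sum\alpha_a\wedge\alpha_a+O(\sqrt m)$, and its energy density is $8\pi^2m\sum|\alpha_a|^2+O(\sqrt m)$. If $r>\dim\Lambda^2$, every positive semidefinite element of $S^2\Lambda^2$ has the form $\sum\alpha_a\otimes\alpha_a$. So on a torus the leading order problem is one of linear algebra.

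These connections give more than instantons concentrated along calibrated submanifolds do. On $\mathbb C^4$ put $\omega_k=dx_k\wedge dy_k$ and
\[
 \Om=\sum_{k<l}\omega_k\wedge\omega_l+\mathrm{Re}\,(dz_1\wedge\dots\wedge dz_4).
\]
The form $\alpha=\omega_1+\omega_2-2\omega_3$ is anti-self-dual. Let $h$ be the orthogonal projection to the third coordinate line and $\Theta$ the derivative of $\Om$ along $h$. On a Cayley plane $\xi$ the form $\Theta$ takes the value $\tr_\xi h\ge0$, whereas $-\alpha\wedge\alpha\wedge\Theta=-4\,\vol$. Hence the class of $-\alpha\wedge\alpha$ is not a limit of positive combinations of Cayley cycles.

On a general manifold we are given only that the sum $\sum\alpha_a\wedge\alpha_a$ is closed. The individual $\alpha_a$ need be neither closed nor globally defined, and $H^2$ may vanish. We shall triangulate the manifold and wrap each simplex many times around a torus. The connections on adjacent tori do not match. However, they can be joined at negligible cost, because the energy does not see topology in codimension greater than four.

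\section{Preliminaries}\label{Sect_Prelim}

Unless stated otherwise, $W$ is a closed connected oriented Riemannian manifold of dimension $n\ge5$, and $r\ge2$. We write $\Lambda^k=\Lambda^kT^*W$ and fix a norm $|\cdot|$ on $H^4(W;\R)$.

\subsection{The Gram tensor of a connection}

An element of $S^2\Lambda^2$ is \emph{positive} if it is a sum of tensors $\alpha\otimes\alpha$. Define the linear map
\[
 w\colon S^2\Lambda^2\to\Lambda^4,\qquad w(\alpha\otimes\alpha)=-\alpha\wedge\alpha .
\]
A quadratic form $q$ on $\Lambda^2$ is a linear form on $S^2\Lambda^2$. For an $(n-4)$-form $\Theta$ define the quadratic form $Q_\Theta$ by $Q_\Theta(\alpha)\vol=-\alpha\wedge\alpha\wedge\Theta$.

A \emph{tensor measure} is a distributional section $S$ of $S^2\Lambda^2$ of order zero. For continuous $q$ put $q[S]=\int_Wq(S)\vol$. The \emph{mass} of a positive $S$ is $q_1[S]$, where $q_1(\alpha)=|\alpha|^2$. Complete $q_1$ to a bounded sequence $(q_k)$ of continuous quadratic forms with dense span and put $\|S\|_*=\sum2^{-k}|q_k[S]|$. For positive measures, convergence in this norm is the same as weak convergence.

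\begin{defn}
The \emph{Gram tensor} of an $SU(r)$-connection $A$ is
\[
 S_A=\frac1{8\pi^2}\sum_aF^a\otimes F^a,
\]
where $F^a$ are the components of $F_A$ in an orthonormal basis of $\mathfrak{su}(r)$. For a bundle $P\to W$ let $\cG(P)$ be the $\|\cdot\|_*$-closure of the set of Gram tensors of smooth connections on $P$.
\end{defn}

The mass of $S_A$ is $\|F_A\|^2/8\pi^2$, and $w(S_A)$ is the Chern--Weil form of $c_2$. Hence
\begin{equation}\label{Eq_CW}
 Q_\Theta[S_A]=c_2(P)\cdot[\Theta]\qquad\text{if }d\Theta=0 .
\end{equation}

Let $S_0=\frac13\sum\alpha_a\otimes\alpha_a$, where $(\alpha_a)$ is an orthonormal basis of the anti-self-dual forms on $\R^4$. Then $w(S_0)=\vol_{\R^4}$. Denote by $\cB$ the cone of finite sums of tensors $\ell^*S_0$, with $\ell\colon T_xW\to\R^4$ linear. It does not depend on the metric. Decomposing a 4-form into simple forms in local orthonormal frames and using a partition of unity, we get a continuous fibrewise map
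\begin{equation}\label{Eq_b}
 b\colon\Lambda^4\to\cB,\qquad w(b(\delta))=\delta,\qquad|b(\delta)|\le C_n|\delta| .
\end{equation}

By a \emph{lump} we mean a smooth $SU(2)$-connection $I$ on a bundle over $\R^4$, together with a trivialization outside a ball in which $I=0$. Its charge is $k(I)=\int w(S_I)\in\Z$. The tensor $\bar S_I=\int_{\R^4}S_I\,dy$ is unchanged if $I$ is translated or rescaled. Both $k$ and $\bar S$ are additive when lumps with disjoint supports are combined. The standard instanton of charge one has $\int S\,dy=S_0$ by symmetry. Cutting it off at a large radius gives lumps of charge one with $\bar S_I$ arbitrarily close to $S_0$. A reflection changes the sign of the charge.

\subsection{Bundles and bounded connections}

The map $c_2\colon BSU(r)\to K(\Z,4)$ is 5-connected. Hence $SU(r)$-bundles over a complex of dimension four are classified by $c_2$. We also need the following standard fact.

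\begin{lem}\label{Lem_Bundle}
Let $Y$ be a finite complex and $x\in H^4(Y;\Q)$. Then some positive integer multiple of $x$ is the second Chern class of an $SU(2)$-bundle.
\end{lem}

\begin{proof}
We may assume that $x$ is given by a map to $K(\Z,4)$. This is the first Postnikov stage of $BSU(2)$, and the groups $\pi_i(BSU(2))$ are finite for $i\ge5$. The mod $p$ cohomology of $K(\Z,4)$ is generated by Steenrod operations on the fundamental class. So multiplication by $p$ on $K(\Z,4)$ kills the reduced mod $p$ cohomology. By induction on the order of a finite coefficient group, multiplication by a suitable integer kills the reduced cohomology with these coefficients. Killing the successive obstructions, we find $M\ge1$ such that multiplication by $M$ lifts to a Postnikov stage beyond $\dim Y$.
\end{proof}

We call a connection on a locally Lipschitz bundle \emph{bounded} if in locally Lipschitz trivializations its connection form and its curvature are locally in $L^\infty$. The pull-back of a smooth connection by a Lipschitz map is bounded, and its curvature is the pull-back of the curvature almost everywhere.

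A locally Lipschitz bundle which is topologically isomorphic to a smooth bundle is isomorphic to it by a locally Lipschitz map. A bounded connection then has the form $A_0+a$, with $A_0$ smooth and $a,\,d_{A_0}a\in L^\infty_{loc}$. Mollifications of $a$ converge in $L^4_{loc}$, and their differentials converge in $L^2_{loc}$. Hence the curvatures converge in $L^2_{loc}$. In particular, the Gram tensor of a bounded connection on $P\to W$ lies in $\cG(P)$.

\section{Connections with prescribed Gram tensor}\label{Sect_Main}

\subsection{Singularities of codimension five}

Let $K$ be a smooth triangulation of $W$ and $L$ its $(n-5)$-skeleton.

\begin{lem}\label{Lem_Removal}
Let $P\to W$ and $P''\to W\setminus L$ be $SU(r)$-bundles such that $c_2(P'')=c_2(P)|_{W\setminus L}$. If $A$ is a bounded connection on $P''$ with $F_A\in L^2(W)$, then $S_A\in\cG(P)$.
\end{lem}

\begin{proof}
On a top simplex of the barycentric subdivision write the barycentric coordinates as $(u,v)\in\R^5\times\R^{n-4}$, where $v$ corresponds to the vertices lying in $L$. Put $t=\sum u_i$. This is a Lipschitz function on $W$ with zero set $L$, and $W\setminus L$ deformation retracts to the four-dimensional complex $\{t=1\}$. Hence we can identify $P''$ with $P|_{W\setminus L}$.

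Given $\e>0$, choose $\delta<1/4$ with $\int_{t\le2\delta}|F_A|^2<\e$. By mollifying and cutting off we find a smooth connection $A_1$ on $P\to W$ with $\int_{t\ge\delta}|F_{A_1}-F_A|^2<\e$.

For $0<\delta'<\delta$ let $s(t)$ be the piecewise affine function with $s(0)=0$, $s(\delta')=\delta$ and $s(t)=t$ for $t\ge2\delta$, which is affine on the two intervals in between. The formula
\[
 \theta(u,v)=\Bigl(\frac st\,u,\ \frac{1-s}{1-t}\,v\Bigr)
\]
defines a bi-Lipschitz homeomorphism of $W$, homotopic to the identity and equal to it on $\{t\ge2\delta\}$. Since $s/t\ge\max(1,s')$, we have $|D\theta|\le Cs/t$, where $C$ depends only on $K$. In barycentric coordinates the Jacobian is
\[
 J=\Bigl(\frac st\Bigr)^4s'\,\Bigl(\frac{1-s}{1-t}\Bigr)^{n-5}.
\]
On $\{\delta'\le t\le2\delta\}$ we have $s'\ge1/2$, and so $|\theta^*F_{A_1}|^2\le CJ\,|F_{A_1}|^2\circ\theta$. The set $\{t\le\delta'\}$ has volume at most $C\delta'^5$. Therefore
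\[
 \int_{t\le2\delta}|\theta^*F_{A_1}|^2\le C\int_{\delta\le t\le2\delta}|F_{A_1}|^2+C\delta^4\delta'\sup|F_{A_1}|^2\le C\e
\]
for small $\delta'$. So the Gram tensor of the bounded connection $\theta^*A_1$ on $\theta^*P\cong P$ tends to $S_A$ in $L^1$ as $\e\to0$.
\end{proof}

\subsection{Grafting}

For each $(n-4)$-simplex $\tau$ of $K$ choose smooth coordinates $(x,y)$ near $\tau$, with $y\in\R^4$ and $\tau\subset\{y=0\}$. We coorient $\tau$ by $y$. A lump $I$ defines the positive tensor measure
\[
 S_{\tau,I}=\bar S_I\ \mathbf 1_\tau(x)\,\delta_0(y),
\]
where $\bar S_I$ is regarded as a tensor in $dy_1,\dots,dy_4$. We regard lumps as $SU(r)$-connections through $SU(2)\subset SU(r)$.

\begin{lem}\label{Lem_Graft}
Let $P,P'\to W$ be $SU(r)$-bundles. Let $I_\tau$ be lumps such that $\sum k(I_\tau)\tau$ is a cycle Poincar\'e dual to $c_2(P)-c_2(P')$. If $S'\in\cG(P')$, then $S'+\sum S_{\tau,I_\tau}\in\cG(P)$.
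\end{lem}

\begin{proof}
We may assume that $S'=S_{A'}$ for a smooth $A'$, and that the lumps are trivial outside the ball of radius $1/2$. Let $d(x)$ be the distance from $x\in\tau$ to $\partial\tau$ in the chosen coordinates. For $\lambda>0$ put
\[
 u=\frac y{\lambda d(x)},\qquad U_\tau=\{x\in\mathrm{int}\,\tau,\ |u|<2\}.
\]
The distance from $x\in\tau$ to any simplex not containing $\tau$ is at least a fixed multiple of $d(x)$. So for small $\lambda$ the sets $U_\tau$ are pairwise disjoint and miss $L$.

Trivialize $P'$ near $\tau$ and write $A'=d+a$. Let $\chi$ be a cut-off function which vanishes on $[0,1]$ and equals $1$ near $2$. On $U_\tau$ replace $a$ by $\chi(|u|)\,a$. The new curvature is $O((\lambda d)^{-1})$, and the slice of $U_\tau$ over $x$ has volume $O((\lambda d)^4)$. Hence the energy in $U_\tau$ is $O(\lambda^2)$.

The connection is now trivial on $\{|u|\le1\}$, and there we replace it by $u^*I_\tau$. On this set $du=(\lambda d)^{-1}(dy+O(\lambda))$. Hence the Gram tensor of $u^*I_\tau$ is $(\lambda d)^{-4}(S_{I_\tau}(u)+O(\lambda))$, which converges weakly to $S_{\tau,I_\tau}$ as $\lambda\to0$.

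We have obtained a bounded connection of finite energy on a bundle over $W\setminus L$. The modification along $\tau$ adds to $c_2$ the Thom class of $\mathrm{int}\,\tau$, multiplied by $k(I_\tau)$. So the new bundle has second Chern class $c_2(P)|_{W\setminus L}$. Apply Lemma~\ref{Lem_Removal} and let $\lambda\to0$.
\end{proof}

\begin{cor}\label{Cor_Change}
There is a constant $C$, depending only on $W$, with the following property. For any $P,P'$ and $S'\in\cG(P')$ there is $S\in\cG(P)$ such that $S-S'$ is positive and has mass at most $C(1+|c_2(P)-c_2(P')|)$.
\end{cor}

\begin{proof}
Fix $K$ and cycles dual to a finite set of generators of $H^4(W;\Z)$. Then each integral class $x$ is dual to a cycle $\sum k_\tau\tau$ with $\sum|k_\tau|\le C(1+|x|)$. Let $I_\tau$ consist of $|k_\tau|$ copies of a fixed lump of charge $\pm1$.
\end{proof}

\subsection{Tori}

\begin{lem}\label{Lem_Torus}
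Let $T$ be an $n$-torus and $S$ a constant positive tensor such that $w(S)$ has rational cohomology class. Assume that $r>n(n-1)/2$ or that $S\in\cB$. For each $\e>0$ there is an integer $M_0\ge1$ with the following property. If $M$ is a positive multiple of $M_0$ and $c_2(P)=M[w(S)]$, then $P$ has a smooth connection $A$ such that the mean value of $S_A/M$ is within $\e$ of $S$.
\end{lem}

\begin{proof}
If $r>n(n-1)/2$, write $S=\sum_{a=1}^{r-1}\alpha_a\otimes\alpha_a$. The connection~\eqref{Eq_Abelian} with $m=M$ has Gram tensor $MS+O(\sqrt M)$. It lives on a bundle $P'$ with $|c_2(P)-c_2(P')|=O(\sqrt M)$. For large $M$ the claim follows from Corollary~\ref{Cor_Change}.

Suppose $S\in\cB$. Approximate $S$ by $S'=\sum t_i\,\ell_i^*S_0$, where $t_i>0$ are rational and $\ell_i\colon T\to\R^4/\Z^4$ are surjective homomorphisms. The form $w(S)-w(S')$ is small and rational. By adding small rational multiples of terms coming from coordinate projections, with suitable orientations, we arrange that $w(S')=w(S)$ and $|S'-S|<\e/2$.

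Choose generic fibres $Z_i=\ell_i^{-1}(p_i)$ and a linear triangulation containing them as subcomplexes. No two of them share an $(n-4)$-simplex. Let $M_0$ be a common denominator of the $t_i$. Along $Z_i$ use the normal coordinate $y=\ell_i-p_i$, and graft $Mt_i$ copies of a lump $I$ of charge one onto the trivial connection. The cycle $\sum Mt_iZ_i$ is dual to $M[w(S)]$, and $H^4(T;\Z)$ has no torsion. So Lemma~\ref{Lem_Graft} gives an element of $\cG(P)$ with mean value $M\sum t_i\,\ell_i^*\bar S_I$. It remains to take $\bar S_I$ close to $S_0$.
\end{proof}

\subsection{The general case}

\begin{thm}\label{Thm_Main}
Let $P_j\to W$ be $SU(r)$-bundles and let $m_j\to\infty$ be such that $c_2(P_j)/m_j\to c$ in $H^4(W;\R)$. For a positive tensor measure $S$ consider the following statements:
\begin{itemize}
\item[(i)] there are smooth connections $A_j$ on $P_j$ with $S_{A_j}/m_j\to S$ weakly;
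\item[(ii)] $w(S)$ is a closed current representing $c$.
\end{itemize}
Then (i) implies (ii). The converse holds in each of the following cases:
\begin{itemize}
\item[(A)] $r>n(n-1)/2$;
\item[(B)] $r\ge2$, $S$ is a continuous section of $\cB$, and $w(S)$ is smooth.
\end{itemize}
\end{thm}

\begin{proof}
The first claim follows from~\eqref{Eq_CW}. Assume (ii). We must show that the $\|\cdot\|_*$-distance from $S$ to $m_j^{-1}\cG(P_j)$ tends to zero.

\emph{Step 1. Regularization.} In case (A) we may assume that $S$ is smooth. Indeed, pick vector fields spanning $TW$ everywhere, and let $\phi_v$ be the composition of their flows for times $v=(v_1,\dots,v_p)$. The map $v\mapsto\phi_v(x)$ is a submersion near $0$. So the average of $\phi_v^*S$ against a smooth probability density concentrated near $v=0$ is smooth. It is positive, satisfies (ii), and converges to $S$ as the density concentrates.

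Thus in both cases $S$ is continuous and $\gamma=w(S)$ is smooth and closed. Fix $\e>0$. Below, $C$ denotes constants independent of $\e$.

\emph{Step 2. Piecewise constant data.} Let $K$ be an iterated standard subdivision of a fixed smooth triangulation. In the affine coordinates of the fixed triangulation, the simplices of these subdivisions have finitely many shapes up to translation and dilation~\cite{Whitney}. Integration of $\gamma$ gives a simplicial cocycle on $K$. The Whitney form of a cocycle is a closed piecewise smooth form, whose restrictions to adjacent simplices agree on their common face. It has constant coefficients on each simplex, because there the cocycle is a coboundary and Whitney forms have affine coefficients.

Whitney interpolation reproduces constant forms, and it is uniformly bounded in the sup norm on simplices of finitely many shapes. So the Whitney form of our cocycle tends uniformly to $\gamma$ as $K$ is refined. After perturbing the cocycle to a rational one we obtain a closed Whitney form $\eta$ with $|\eta-\gamma|<\e$. In particular $|[\eta]-c|\le C\e$. Write $\eta_\sigma$ for the constant form $\eta|_\sigma$.

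In each top simplex $\sigma$ choose an interior point $x_\sigma$ and put
\[
 S_\sigma=S(x_\sigma)+b\bigl(\eta_\sigma-\gamma(x_\sigma)\bigr),
\]
with $b$ as in~\eqref{Eq_b}. Extend $S_\sigma$ to $\sigma$ with constant coefficients. Then $S_\sigma$ is positive, lies in $\cB$ in case (B), and satisfies $w(S_\sigma)=\eta_\sigma$. If $K$ is fine enough, $|S_\sigma-S|\le C\e$ on $\sigma$.

\emph{Step 3. A complex of tori.} Let $V$ be the set of vertices of $K$ and $\lambda\colon W\to\R^V$ the embedding by barycentric coordinates. For a simplex $\sigma$ of any dimension put
\[
 T_\sigma=\Bigl\{z\in\R^V/\Z^V\ \Big|\ z_v=0\text{ for }v\notin\sigma,\ \ \sum z_v=0\Bigr\},\qquad\TT=\bigcup_\sigma T_\sigma .
\]
Then $T_\sigma$ is a torus whose tangent space is identified with that of $\sigma$. Moreover $T_\sigma\cap T_{\sigma'}=T_{\sigma\cap\sigma'}$, where $T_\emptyset=\{0\}$. So the invariant forms $\eta_\sigma$ on the tori $T_\sigma$ agree on intersections. They define a class $\hat\eta\in H^4(\TT;\Q)$, since $\TT$ can be triangulated with rational vertices.

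For an integer $N\ge1$ the Lipschitz map
\[
 f_N\colon W\to\TT,\qquad f_N=N\lambda\bmod\Z^V,
\]
sends $\sigma$ to $T_\sigma$, with differential $N\cdot\mathrm{id}$. Hence $f_N^*\hat\eta=N^4[\eta]$.

For each of the finitely many top simplices apply Lemma~\ref{Lem_Torus} to $T_\sigma$, $S_\sigma$ and $\e$. Let $M_0$ be the product of the resulting integers. Lemma~\ref{Lem_Bundle}, applied to $M_0\hat\eta$, gives an $SU(r)$-bundle $E\to\TT$ with $c_2(E)=M\hat\eta$, where $M_0$ divides $M$. We get smooth connections $A_\sigma$ on $E|_{T_\sigma}$ such that the mean value $S'_\sigma$ of $S_{A_\sigma}/M$ is within $\e$ of $S_\sigma$.

Extend $E$ to a smooth bundle over a neighbourhood of $\TT$ in $\R^V/\Z^V$, and choose any smooth connection $B$ on it. Write $A_\sigma=B|_{T_\sigma}+a_\sigma$. From now on all these data are fixed.

\emph{Step 4. Wrapping.} Let $\chi_{\sigma,N}$ be a cut-off function with compact support in the interior of $\sigma$, equal to $1$ at distance more than $1/N$ from $\partial\sigma$, and with $|d\chi_{\sigma,N}|=O(N)$. Define the bounded connection
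\[
 B_N=f_N^*B+\sum_\sigma\chi_{\sigma,N}\,f_N^*a_\sigma\qquad\text{on }f_N^*E.
\]
Its curvature is $O(N^2)$ everywhere. Outside a set of volume $O(1/N)$ it equals $f_N^*A_\sigma$ on each $\sigma$, and there its Gram tensor is $N^4S_{A_\sigma}(Nx)$. A rapidly oscillating periodic function converges weakly to its mean value. Hence
\begin{equation}\label{Eq_Wrap}
 \frac{S_{B_N}}{MN^4}\longrightarrow S'\qquad(N\to\infty),
\end{equation}
where $S'$ equals $S'_\sigma$ on $\sigma$. Notice that $|S'-S|\le C\e$.

\emph{Step 5. Passing to the given bundles.} Put $N_j=\lfloor(m_j/M)^{1/4}\rfloor$, so that $MN_j^4/m_j\to1$. Since $c_2(f_N^*E)=MN^4[\eta]$ over $\R$,
\[
 |c_2(P_j)-c_2(f_{N_j}^*E)|\le(C\e+o(1))\,m_j .
\]
By Corollary~\ref{Cor_Change}, some element of $\cG(P_j)$ differs from $S_{B_{N_j}}$ by a measure of mass at most $(C\e+o(1))m_j$. The constant in that corollary comes from a fixed triangulation, so it does not depend on $\e$. Together with~\eqref{Eq_Wrap} this gives
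\[
 \limsup_j\ \dist\bigl(S,\,m_j^{-1}\cG(P_j)\bigr)\le C\e .
\]
As $\e$ is arbitrary, the theorem follows.
\end{proof}

The construction also has a version with compact support.

\begin{prop}\label{Prop_Support}
Let $S$ be a continuous section of $\cB$ with compact support in an open ball $U\subset\R^n$, such that $w(S)$ is smooth and closed. Then there are numbers $m_j\to\infty$ and smooth $SU(2)$-connections $A_j$, trivialized and trivial outside a compact subset of $U$, with $S_{A_j}/m_j\to S$ weakly.
\end{prop}

\begin{proof}
Embed $U$ in $W=S^n$ and follow Steps 2--4. Let $K_0$ be the union of the top simplices which miss the support of $S$. For fine $K$ it contains a neighbourhood of $W\setminus U$. Choose the rational cocycle to vanish on $K_0$. Then $\hat\eta$ vanishes on $\TT_0=\bigcup_{\sigma\subset K_0}T_\sigma$, and we apply Lemma~\ref{Lem_Bundle} to $\TT/\TT_0$. We can thus take $E$ and $B$ to be trivial near $\TT_0$, and $a_\sigma=0$ for $\sigma\subset K_0$. Then $B_N$ is trivial over $K_0$, and its mollifications are trivial near $W\setminus U$. Now use~\eqref{Eq_Wrap} and let $\e\to0$.
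\end{proof}

\section{Instantons and taming forms}\label{Sect_Appl}

\subsection{The infimum of the energy}

In what follows closed forms $\Theta$ are smooth and of degree $n-4$. The data $P_j$, $m_j$ and $c$ are as in Theorem~\ref{Thm_Main}.

\begin{thm}\label{Thm_Dual}
Let $r>n(n-1)/2$. Let $q$ be a continuous quadratic form on $\Lambda^2$ such that $q-Q_{\Theta_0}$ is positive definite for some closed $\Theta_0$. Then
\[
 \lim_{j\to\infty}\frac1{m_j}\inf_Aq[S_A]=\nu(q):=\sup\bigl\{c\cdot[\Theta]\ \big|\ d\Theta=0,\ Q_\Theta\le q\bigr\},
\]
where $A$ runs over the smooth connections on $P_j$.
\end{thm}

\begin{proof}
By~\eqref{Eq_CW} the lower limit is at least $\nu(q)$.

The function $\nu$ is concave and positively homogeneous on the Banach space of continuous quadratic forms, with values in $[-\infty,\infty)$. Indeed, if $\gamma$ is a smooth representative of $c$, then $\nu(q')\le q'[b(\gamma)]$. Near $q$ we have $\nu\ge c\cdot[\Theta_0]$. Hence $\nu$ is continuous at $q$ and has a supergradient there, which is a tensor measure $S$. By homogeneity
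\[
 q[S]=\nu(q),\qquad q'[S]\ge\nu(q')\quad\text{for all }q'.
\]
For $q'\ge0$ we have $\nu(q')\ge0$, so $S$ is positive. Taking $q'=\pm Q_\Theta$ gives $Q_\Theta[S]=c\cdot[\Theta]$ for all closed $\Theta$. Thus $w(S)$ is closed and represents $c$. Theorem~\ref{Thm_Main} provides connections with $q[S_{A_j}]/m_j\to q[S]=\nu(q)$.
\end{proof}

\begin{cor}\label{Cor_YM}
For $x\in H^4(W;\R)$ put
\[
 \|x\|_{YM}=\sup\{x\cdot[\Theta]\mid d\Theta=0,\ Q_\Theta\le|\cdot|^2\}.
\]
If $r>n(n-1)/2$, then as $|c_2(P)|\to\infty$
\[
 \inf_A\|F_A\|^2=8\pi^2\,\|c_2(P)\|_{YM}+o(|c_2(P)|),
\]
uniformly over all $SU(r)$-bundles $P$.
\end{cor}

\begin{proof}
The function $\|\cdot\|_{YM}$ is finite and sublinear, hence continuous. Given any sequence with $m_j=|c_2(P_j)|\to\infty$, pass to a subsequence along which $c_2(P_j)/m_j$ converges. Apply Theorem~\ref{Thm_Dual} with $q=|\cdot|^2$ and $\Theta_0=0$.
\end{proof}

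\subsection{Almost instantons}

Let $\Lambda^2=\Lambda^2_+\oplus\Lambda^2_-$ be an orthogonal splitting into nonzero subbundles. For a $Spin(7)$-structure $\Om$ the ranks are $7$ and $21$, and for a $G_2$-structure $\varphi$ they are $7$ and $14$. With our conventions
\begin{equation}\label{Eq_Q}
 Q_\Om(\alpha)=|\alpha|^2-4|\alpha^+|^2,\qquad Q_\varphi(\alpha)=|\alpha|^2-3|\alpha^+|^2 .
\end{equation}
The forms $\Om$ and $\varphi$ need not be closed. The Hermitian Yang--Mills equations are of the same type.

\begin{defn}
A closed form $\Theta$ is \emph{taming} if $Q_\Theta$ is positive definite on $\Lambda^2_-$. The bundles $P_j$ carry \emph{almost instantons} if they have smooth connections with $\|F_{A_j}^+\|^2=o(m_j)$.
\end{defn}

For $Spin(7)$-structures this is stronger than positivity on Cayley planes, as the example in Section~\ref{Sect_Toy} shows after adding a small multiple of $\Om$ to $\Theta$.

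\begin{thm}\label{Thm_Taming}
Let $r>n(n-1)/2$.
\begin{itemize}
\item[(a)] Suppose a taming form exists. Then
\[
 \lim_{j\to\infty}\frac{\inf_A\|F_A^+\|^2}{8\pi^2m_j}=\sup\bigl\{c\cdot[\Theta]\ \big|\ d\Theta=0,\ Q_\Theta(\alpha)\le|\alpha^+|^2\text{ for all }\alpha\bigr\}.
\]
The bundles $P_j$ carry almost instantons iff $c\cdot[\Theta]\ge0$ for every taming form $\Theta$.
\item[(b)] Suppose no taming form exists. Then the trivial $SU(r)$-bundle has connections with $\|F_{A_j}\|\to\infty$ and $\|F_{A_j}^+\|/\|F_{A_j}\|\to0$.
\end{itemize}
Consequently, an estimate
\begin{equation}\label{Eq_Estimate}
 \|F_A\|^2\le C\bigl(\|F_A^+\|^2+|c_2(P)|+1\bigr)
\end{equation}
holds for all $SU(r)$-connections iff a taming form exists.
\end{thm}

\begin{proof}
Put $q(\alpha)=|\alpha^+|^2$. If $\Theta$ is taming, then $q+tQ_\Theta$ is positive definite for small $t>0$. With~\eqref{Eq_CW} this gives~\eqref{Eq_Estimate}. It also shows that Theorem~\ref{Thm_Dual} applies, which gives the formula in (a).

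If $c\cdot[\Theta]<0$ for a taming form $\Theta$, the competitor $-t\Theta$ shows that $\nu(q)>0$. Conversely, assume that $c$ is nonnegative on all taming forms, and let $\Theta'$ be closed with $Q_{\Theta'}\le q$. Then $t\Theta-\Theta'$ is taming for all $t>0$. Hence $c\cdot[\Theta']\le0$, and $\nu(q)=0$.

In case (b) work in the space of continuous quadratic forms on $\Lambda^2_-$. The subspace of restrictions of the forms $Q_\Theta$, with $d\Theta=0$, misses the open cone of positive definite forms. By the Hahn--Banach theorem there is a nonzero positive measure $S$ with values in $S^2\Lambda^2_-$ such that $Q_\Theta[S]=0$ for all closed $\Theta$. So $w(S)$ is closed and represents zero. Apply Theorem~\ref{Thm_Main} with $P_j$ trivial and $m_j=j$. As $q[S]=0$ and $S$ has positive mass, the connections obtained have the required properties.
\end{proof}

For exceptional holonomy an open set of classes can be reached in every rank.

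\begin{thm}\label{Thm_Holonomy}
Let $W$ be closed with holonomy $Spin(7)$ or $G_2$. Put $\psi=\Om$, respectively $\psi=*\varphi$. There is an open cone $\mathcal C\subset H^4(W;\R)$ containing $[\psi]$ with the following property. For every $r\ge2$ and $c\in\mathcal C$, any sequence of $SU(r)$-bundles with $c_2(P_j)/m_j\to c$ and $m_j\to\infty$ carries almost instantons. In particular
\[
 \frac{\inf_A\|F_A\|^2}{8\pi^2\,c_2(P_j)\cdot[*\psi]}\longrightarrow1 .
\]
For each rational $c\in\mathcal C$ such sequences of $SU(2)$-bundles exist.
\end{thm}

\begin{proof}
Fix a point of $W$. Let $\xi$ run over the $\psi$-calibrated 4-planes, i.e. the Cayley or coassociative planes, and let $d\xi$ be the invariant probability measure on them. Let $S_\xi\in\cB$ be the pull-back of $S_0$ by the orthogonal projection to $\xi$. Then $\vol_\xi=w(S_\xi)$ is the volume form of $\xi$, and $Q_{*\psi}(S_\xi)=\langle\vol_\xi,\psi\rangle=1$. Since $S_\xi$ has trace one, \eqref{Eq_Q} shows that $S_\xi\in S^2\Lambda^2_-$.

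Let $\mathcal V\subset\Lambda^4$ be the span of the forms $\vol_\xi$. Recall the decompositions of $\Lambda^4$ into irreducible summands~\cite[Ch.\,10]{Joyce}. Their dimensions are $1,7,27,35$ for $Spin(7)$, the last summand consisting of the anti-self-dual forms, and $1,7,27$ for $G_2$. In both cases $\Lambda^4_7$ is the tangent space to the $SO(n)$-orbit of $\psi$. Since $\xi$ maximizes $\psi$, the form $\vol_\xi$ is orthogonal to $\Lambda^4_7$. Its component along $\psi$ has squared norm $1/14$, respectively $1/7$. In the $Spin(7)$ case its self-dual and anti-self-dual parts both have squared norm $1/2$. So in both cases $\vol_\xi$ has a nonzero component in each summand other than $\Lambda^4_7$. The summands are pairwise nonisomorphic, and therefore $\mathcal V=(\Lambda^4_7)^\perp$.

By invariance $\int\vol_\xi\,d\xi=\psi/|\psi|^2$. The endomorphism $G(v)=\int\langle v,\vol_\xi\rangle\vol_\xi\,d\xi$ of $\mathcal V$ is positive definite. For small $v\in\mathcal V$ the density in
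\[
 S(v)=\int\bigl(|\psi|^2+\langle G^{-1}v,\vol_\xi\rangle\bigr)\,S_\xi\,d\xi
\]
is positive. Thus $S(v)$ is a positive multiple of a point in the convex hull of the compact set $\{S_\xi\}$. So $S(v)\in\cB\cap S^2\Lambda^2_-$, and $w(S(v))=\psi+v$.

For full holonomy one has $b^4_7=0$~\cite[Ch.\,10]{Joyce}, i.e. all harmonic 4-forms are sections of $\mathcal V$. Let $\mathcal C$ be the cone generated by the classes $[\psi+v]$, with $v$ harmonic and small. Theorem~\ref{Thm_Main}(B), applied to a multiple of $S(v)$, gives almost instantons. The energy asymptotics follow from~\eqref{Eq_CW} and~\eqref{Eq_Q}. The last claim is Lemma~\ref{Lem_Bundle} applied to the classes $jc$.
\end{proof}

\subsection{Spinor bundles}

Let $X$ be a closed Riemannian spin four-manifold and $\rho\colon\mathbb W^+\to X$ its positive spinor bundle. Equip the total space with the $Spin(7)$-structure $\Om$ of~\cite{BS} in the form used in~\cite[Sect.\,3.3]{Haydys}. The horizontal planes $H$ of the Levi-Civita connection are Cayley planes isometric to $TX$, and they are orthogonal to the Euclidean fibres. Let $\Phi$ be the curvature of the $Sp(1)$-connection on $\mathbb W^+$. It vanishes iff $X$ is locally hyperK\"ahler, and in that case $d\Om=0$.

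\begin{thm}\label{Thm_Spinor}
Assume $\Phi\not\equiv0$. For every $\e>0$ there is an $SU(2)$-connection on $\mathbb W^+$, trivial outside a compact subset of an open ball, such that
\[
 \|F_A\|\ge1/\e,\qquad\|F_A^+\|\le\e\|F_A\| .
\]
In particular, no bounded closed 4-form $\Theta$ satisfies $Q_\Theta\ge\delta|\cdot|^2$ on $\Lambda^2_-$ with a constant $\delta>0$.
\end{thm}

\begin{proof}
Away from the zero section, the $Sp(1)$-bundle of $\rho^*\mathbb W^+$ is trivialized by the tautological section $y/|y|$. Let $\kappa$ be the difference between the resulting flat connection and the pull-back $\nabla$ of the Levi-Civita connection. Then $\kappa$ vanishes on horizontal vectors, $|\kappa|\le C/|y|$, and
\[
 d_\nabla\kappa=-\rho^*\Phi-\kappa\wedge\kappa .
\]
Choose a smooth function $h\ge0$ supported in a small ball of $X$, with $h\Phi\not\equiv0$, and put $\zeta=-h*\Phi$. Let $\chi\ge0$ be a nonzero smooth function supported in $(1,2)$. For large $R$ define
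\[
 \beta=\chi(|y|/R)\,\langle\kappa\wedge\rho^*\zeta\rangle .
\]
Since $|d|y||=1$, we have
\[
 d\beta=f\,\rho^*\vol_X+\delta_R,\qquad f=\chi(|y|/R)\,\rho^*(h|\Phi|^2),\qquad|\delta_R|\le C/R .
\]
All terms are supported in a compact set of volume $O(R^4)$, which lies in an open subset diffeomorphic to a ball. Moreover $\int f=c_0R^4$ with $c_0>0$.

Put $S=fS_H+b(\delta_R)$. This is a continuous section of $\cB$ with $w(S)=d\beta$. Its mass is at least $c_0R^4$. As $H$ is Cayley, $S_H\in S^2\Lambda^2_-$, so $q[S]\le CR^3$ for $q(\alpha)=|\alpha^+|^2$. Choose $R$ large and apply Proposition~\ref{Prop_Support}. This proves the first claim.

A form $\Theta$ as in the last claim would satisfy $Q_\Theta(\alpha)\ge\frac\delta2|\alpha|^2-C|\alpha^+|^2$. But $Q_\Theta[S_A]=0$ for the connections just constructed, because $\Theta$ is exact on the ball. For small $\e$ this is a contradiction.
\end{proof}

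Thus the structure used in~\cite{Haydys} is uniformly tamed by a bounded closed form only if it is itself closed. The theorem says nothing about warped structures on $\mathbb W^+$, such as the torsion-free one over $S^4$~\cite{BS}.

\section{Concluding remarks}\label{Sect_Concl}

In Theorem~\ref{Thm_Taming}(a) almost instantons cannot in general be replaced by instantons, even for closed $\Om$. Consider a constant Cayley form on $T^8$. For $\Theta\in\Lambda^4_7$ the form $Q_\Theta$ vanishes on $\Lambda^2_-$, since it is the derivative of $Q_\Om$ along a rotation and $\Lambda^2_-$ is the top eigenspace of $Q_\Om$. So the second Chern class of an instanton is orthogonal to $\Lambda^4_7$. For a fixed nonzero rational class this is a nontrivial analytic condition on $\Om$. Hence for generic $\Om$ all $SU(r)$-instantons have $c_2=0$ and are flat. Nevertheless, the constant tensor $S(0)$ from the proof of Theorem~\ref{Thm_Holonomy} gives almost instantons with $c=[\Om]$.

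For holonomy $Spin(7)$ this obstruction is absent, but the index matters. The expected dimension of the moduli space of $SU(2)$-instantons with $c_2=mc$ is $-\frac43m^2c^2+O(m)$, which is negative for $c$ near $[\Om]$. In large rank the index also depends on $c_3$ and $c_4$. By Lemma~\ref{Lem_Removal} these classes have no influence on $\cG(P)$. It is therefore natural to ask whether every rational class in the interior of the cone of Theorem~\ref{Thm_Taming}(a) has a multiple represented by an exact instanton of large rank. This would require pointwise control of the error and a uniform linear theory, and the present method provides neither.

Finally, I do not know whether the bound $r>n(n-1)/2$ in Corollary~\ref{Cor_YM} and Theorem~\ref{Thm_Taming} can be replaced by $r\ge2$.

\end{document}
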